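\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\SS{{\mathcal S}}
\def\NN{{\mathcal N}}
\def\lk{{\rm lk}}
\newcommand{\cut}{\smallsetminus}

\title{Higher connectivity of the boundary of the free splitting complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For $n\geq 3$, we prove that the Gromov boundary of the free splitting complex of $F_n$ is $(n-3)$--connected and
locally $(n-3)$--connected. In fact, in a visual metric every sphere of dimension at most $n-3$ bounds a ball of
comparable diameter. The same methods show that the complex itself is $(n-3)$--connected at infinity.

\smallskip

\begin{center}
{\em AMS subject classification = 20F65 (Primary), 20E05, 20F67, 57M07}
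\end{center}
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction.}
%%%%%%%%%%%%%%%%%%%%%%

\subsection{Statement of results.}

Fix $n\geq 3$, let $M$ be the connected sum of $n$ copies of $S^1\times S^2$, and let $F=\pi_1(M)$, a free group of rank
$n$. The \textit{sphere complex} $\SS$ has a vertex for each isotopy class of essential sphere in $M$ and a simplex for
each system of disjoint, pairwise nonisotopic essential spheres \cite{hatcher}. Passing to dual trees identifies $\SS$
with the \textit{free splitting complex} of $F$ \cite{AS}. Handel and Mosher \cite{HM} proved that $\SS$ is Gromov
hyperbolic. Our main result concerns its Gromov boundary $\partial\SS$.

\begin{theorem}[Linear connectivity] \label{T:main}
For any visual metric on $\partial\SS$ there is a constant $\Lambda$ with the following property. If $0\leq k\leq n-3$,
then every map $f:S^k\to\partial\SS$ extends to a map $\bar f:B^{k+1}\to\partial\SS$ with
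\[ {\rm diam}\,\bar f(B^{k+1})\leq \Lambda\,{\rm diam}\,f(S^k). \]
In particular, $\partial\SS$ is $(n-3)$--connected and locally $(n-3)$--connected.
\end{theorem}

Much is known about the corresponding problem for the curve complex of a surface. Connectivity of the boundary was
proved for most surfaces by Leininger and Schleimer \cite{LS}, and local path-connectivity for once-punctured surfaces
by Leininger, Mj and Schleimer \cite{LMS}. Gabai \cite{gabai1,gabai2} proved path-connectivity in all nonexceptional
cases, and then higher connectivity in a range growing with the complexity. Wright \cite{wright} proved that the
boundary is linearly connected, which is the case $k=0$ of the property in Theorem \ref{T:main}; see \cite{CP} for work
toward $k=1$.

For free groups, Bestvina, Chaika and Hensel \cite{BCH} showed that the boundary of the free factor complex is
path-connected and locally path-connected when $n\geq 18$. They ask whether this holds for $n\geq 3$ and whether higher
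connectivity holds in large rank, and Wright \cite[Question 1.8]{wright} asks about linear connectivity. Theorem
\ref{T:main} answers all three questions with the free splitting complex in place of the free factor complex. We know of
no earlier result on the higher connectivity of $\partial\SS$. Its points are studied in \cite{hamenstadt}, but our
proof does not use any description of them.

It is also shown in \cite{BCH} that $\SS$ is one-ended for $n\geq 18$. We extend this to $n\geq3$ and to higher
dimensions. Fix a vertex $o\in\SS$ and call $h(z)=d(o,z)$ the \textit{height} of a vertex $z$.

\begin{theorem} \label{T:infinity}
There is a constant $C=C(n)$ so that, for all $r\geq 0$ and $k\leq n-3$, every $k$--sphere in the subcomplex of $\SS$
spanned by the vertices of height at least $r+C$ is null-homotopic in the subcomplex spanned by the vertices of height
at least $r$.
\end{theorem}

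Both theorems come from an exact combinatorial statement. For a sphere system $\sigma$ with connected complement, let
$Z(\sigma)$ be the set of vertices of $\SS$ in whose dual tree $\pi_1(M\cut\sigma)$ fixes a point. Let $Y_r\subset\SS$
be the subcomplex of those $\sigma$ for which $M\cut\sigma$ is connected but not simply connected, and every vertex of
$Z(\sigma)$ has height at least $r$. Since $\sigma\subset Z(\sigma)$, the vertices of $Y_r$ have height at least $r$.

\begin{theorem} \label{T:retract}
For every $r\geq 0$ and every finite subcomplex $L\subset Y_r$ there is a map $\theta:L\to Y_{r+1}$ which is the identity
on $L\cap Y_{r+1}$ and moves points a distance at most $2$. Consequently every $Y_r$ is $(n-3)$--connected.
\end{theorem}

Pushing away from a base point one step at a time is the strategy of Schleimer \cite{schleimer} and Wright \cite{wright}
in the curve complex. To gain one degree of connectivity for each unit of rank, we slide the boundary spheres of a
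submanifold of $M$ along a filling element. This is a version of the point-pushing technique of \cite{LS,LMS}.

We remark that for $n=2$ the boundary is totally disconnected. For $n\geq3$ we do not know whether the range $k\leq n-3$
is optimal. Our method stops there because $Y_r$ has dimension $n-2$. For comparison, ${\rm Out}(F)$ is
$(2n-5)$--connected at infinity \cite{BF}.

\subsection{Notation and conventions.}

Maps between spaces are continuous, and we say \textit{function} when continuity is not required. A map of a finite
complex is \textit{null-homotopic} if it extends over the cone. For the empty complex, this says that the target is
nonempty.

\subsubsection{Spheres and splittings.}

The distance $d$ between vertices of $\SS$ is measured in the $1$--skeleton. For each point of $\SS$ we choose a vertex
of the smallest simplex containing it, and we use these vertices to extend $d$ and $h$ to all points. Every point then
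has a neighborhood of diameter at most $2$.

A sphere system $\sigma$ has a dual $F$--tree $T_\sigma$ with trivial edge stabilizers, and $T_\sigma$ collapses onto
$T_\tau$ for each face $\tau\subset\sigma$. In such a tree a nontrivial elliptic element fixes exactly one vertex. The
stabilizer of a vertex meets any finitely generated subgroup $B<F$ in a free factor of $B$. The action on the tree dual
to a maximal system is free.

An essential sphere in the universal cover $\widetilde M$ divides the space of ends $\partial F$ into two nonempty sets,
its \textit{sides}. By Laudenbach's theorem \cite{laudenbach}, a sphere in $M$ is determined up to isotopy by the sides
of a lift. For a nontrivial free factor $B<F$, let $Z(B)$ be the set of vertices $z$ for which $B$ is elliptic in $T_z$.
Equivalently, no lift of $z$ separates the limit set of $B$. Thus $Z(\sigma)=Z(\pi_1(M\cut\sigma))$.

\subsubsection{Pieces and cut systems.}

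A \textit{piece} is a compact connected $3$--dimensional submanifold $N\subset M$ whose boundary consists of essential
spheres. We allow $N=M$. The group $\pi_1(N)$ is a free factor of $F$, defined up to conjugacy, and its rank is the
\textit{rank} of $N$.

A \textit{cut system} in $N$ is a sphere system $\zeta\subset N$ with connected complement. We write $N\cut\zeta$ for
the piece obtained by deleting an open regular neighborhood of $\zeta$. Its rank is that of $N$ minus the number
$|\zeta|$ of spheres. The cut systems in $N$ form a complex $Y(N)$. Comparing sides shows that $Y(N)$ embeds in $\SS$,
and we regard it as a subcomplex. Then $Y(N)\subset Y(N')$ whenever $N\subset N'$. We will use the following result
\cite[Theorem 3]{HV}; see also \cite{hatcher}.

\begin{theorem}[Hatcher--Vogtmann] \label{T:HV}
If $N$ has rank $m$, then $Y(N)$ is $(m-2)$--connected.
\end{theorem}

Note that $Y_0$ is the $(n-2)$--skeleton of $Y(M)$, so it is $(n-3)$--connected. We set $Y_r=Y_0$ for $r<0$.

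\subsubsection{Surgery.}

We refer to \cite[Section 2]{HH} for normal position and surgery paths. Any sphere system can be put in normal position
with respect to a sphere $v$. A lift of one of its spheres then meets a lift of $v$ if and only if all four
intersections of their sides are nonempty, and in that case they meet in one circle \cite{hatcher,GP}.

Surgery on a sphere $z$ along an innermost disk of $v$ produces two spheres, the \textit{children} of $z$. They are
disjoint from $z$, and each has smaller intersection number with $v$. A lift of a child has a side of the form $U\cap
V$, where $U$ and $V$ are sides of lifts of $z$ and $v$. A \textit{descendant} of $z$ is a sphere obtained by repeatedly
passing to a child.

Hilion and Horbez \cite[Theorem 1.2]{HH} proved that surgery paths are unparameterized quasigeodesics with constants
depending only on $n$. A surgery path issuing from one child of $z$ is carried by a surgery path issuing from the pair
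of children; this is combing by expansion \cite[Section 4]{HH}. By induction, every descendant of $z$ belongs to a
system on some surgery path from $z$ to $v$. Hence there is a constant $\kappa_0=\kappa_0(n)$ so that all descendants of
$z$ lie within $\kappa_0$ of any geodesic $[z,v]$.

The first part of the next lemma is Hatcher's contraction of $\SS$ \cite{hatcher}, in the form given to it in
\cite{HOP}.

\begin{lemma} \label{L:surgery}
\begin{enumerate}
\item A finite subcomplex $L$ lying within $D$ of a vertex $v$ is null-homotopic in a finite subcomplex lying within
$D+\kappa_0$ of $v$.
\item There is an integer $\kappa=\kappa(n)$ so that, for every nontrivial free factor $B$, any geodesic with endpoints
in $Z(B)$ lies within $\kappa$ of $Z(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix a lift $\widetilde v$ of $v$. If no vertex of $L$ crosses $v$, then $L$ lies in the star of $v$ and we are done.
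Otherwise, consider the finitely many lifts of vertices of $L$ that cross $\widetilde v$. Among all their sides choose
one, $U$, that is minimal under inclusion. Say $U$ is a side of the lift $\widetilde z$ of $z$.

Let $\alpha$ be any simplex of $L$ containing $z$, in normal position with respect to $v$. The disk that $\widetilde z$
cuts from $\widetilde v$ on the side of $U$ is innermost for $\alpha$, since another lift meeting it would have a side
properly contained in $U$. Fix a side $V$ of $\widetilde v$. The child $z'$ with side $U\cap V$ does not depend on
$\alpha$, and it is disjoint from $\alpha$. So replacing $z$ by $z'$ defines a simplicial map of $L$ contiguous to the
inclusion. This lowers the sum of the intersection numbers of the vertices with $v$. After finitely many steps we reach
the star of $v$, having used only descendants of vertices of $L$.

(2) Let $z,v\in Z(B)$. No lift of $z$ or $v$ separates the limit set of $B$, so no lift of a child of $z$ does. Passing
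to children repeatedly gives an edge path from $z$ to $v$ with vertices in $Z(B)$. This path stays within $\kappa_0$ of
$[z,v]$, and so $[z,v]$ stays within $2\kappa_0+1$ of the path.
\end{proof}

\subsubsection{The boundary.} \label{S:boundary}

Fix an integer $\delta$ so that geodesic triangles in the $1$--skeleton of $\SS$ are $\delta$--slim. Write
$(\cdot|\cdot)$ for the Gromov product based at $o$. A \textit{visual metric} on $\partial\SS$ is a metric comparable,
up to a multiplicative constant, to $e^{-\epsilon(\xi|\eta)}$ for some $\epsilon>0$. We use two standard facts, neither
of which requires properness; see \cite[Section 5]{vaisala}.
\begin{itemize}
\item For each $\xi\in\partial\SS$ and each integer $r\geq0$ there is a vertex $a$ with $h(a)=r$ and with $(a|\xi)\geq
r-C$, where $C=C(\delta)$.
\item If $d(b_r,b_{r+1})\leq C$ and $h(b_r)\geq r-C$ for all $r\geq r_0$, then $b_r$ converges to a point
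$\xi\in\partial\SS$, and $(b_r|\xi)\geq r-C'$ with $C'=C'(C,\delta)$.
\end{itemize}
The second holds because $(b_r|b_{r+1})\geq r-2C$, so that the visual distances between successive terms are dominated
by a geometric series.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sliding boundary spheres.} \label{S:slide}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section we fix the integer $r\geq 0$.

\subsection{Neutral systems.}

For a piece $N$, define
\[ E(N)=\{\, z\in\SS^{(0)} \mid h(z)\leq r \mbox{ and } \pi_1(N) \mbox{ is elliptic in } T_z \,\}. \]
If $N\subset N'$ then $E(N')\subset E(N)$, and $E(M)=\emptyset$. We call $N$ \textit{high} if it has positive rank and
every vertex of $E(N)$ has height exactly $r$.

A cut system $\zeta$ in $N$ is \textit{neutral in $N$} if $N\cut\zeta$ has positive rank and
\[ E(N\cut\zeta)=E(N). \]
The neutral systems form a subcomplex $\NN(N)\subset Y(N)$. In this language, a cut system $\sigma$ in $M$ lies in $Y_r$
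if and only if $M\cut\sigma$ is high, and $Y_{r+1}=\NN(M)$.

\begin{lemma} \label{L:span}
If $N\subset N'$, then $\NN(N)\subset\NN(N')$.
\end{lemma}
\begin{proof}
Let $\zeta$ be neutral in $N$ and take a base point in $N\cut\zeta$. Suppose $z\in E(N'\cut\zeta)$. Then $z\in
E(N\cut\zeta)=E(N)$, so both $\pi_1(N'\cut\zeta)$ and $\pi_1(N)$ are elliptic in $T_z$. Both contain the nontrivial
group $\pi_1(N\cut\zeta)$, so they fix the same vertex. Together they generate $\pi_1(N')$, because loops dual to the
spheres of $\zeta$ can be chosen in $N$. Hence $z\in E(N')$.
\end{proof}

An \textit{enlargement} of $N$ is a piece $N'\supset N$ containing an arc which misses the interior of $N$ and joins two
different boundary spheres of $N$. We call such an arc a \textit{corridor}. The rest of this section is devoted to the
following.

\begin{proposition} \label{P:key}
Let $N$ be a high piece with enlargements $N_1,\ldots,N_l$, where $l\geq1$, and set
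\[ W=Y(N)\cap\NN(N_1)\cap\cdots\cap\NN(N_l). \]
Then every finite subcomplex $K\subset\NN(N)$ is null-homotopic in $W$.
\end{proposition}

Note that $\NN(N)\subset W$ by Lemma \ref{L:span}. The plan is to contract $K$ in $Y(N)$, to move the contraction into
$W$ by a large twist, and then to connect $K$ to its twisted image inside $W$.

\subsection{Marked trees.}

Let $N$ be a piece of rank $m\geq1$ with boundary spheres $p_1,\ldots,p_s$. Fix a component $\widetilde
N\subset\widetilde M$ of its preimage, with stabilizer $B\cong\pi_1(N)$, and fix lifts $\widetilde
p_i\subset\partial\widetilde N$.

The lifts of a cut system $\zeta\subset N$ divide $\widetilde N$ into regions. The dual tree $R_\zeta$ is a free
splitting of $B$ with one orbit of vertices. Let $x_i(\zeta)\in R_\zeta$ be the vertex whose region contains $\widetilde
p_i$. We call
\[ (R_\zeta;\,x_1(\zeta),\ldots,x_s(\zeta)) \]
the \textit{marked tree} of $\zeta$. It records the sides of the lifts of $\zeta$, and so determines $\zeta$ up to
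isotopy. Passing to a face of $\zeta$ corresponds to collapsing orbits of edges.

Every choice of $s$ vertices of $R_\zeta$ is the marking of some cut system. To see this, cap off the boundary of $N$
with balls, and drag each ball into the prescribed region by an ambient isotopy. The vertex stabilizers of $R_\zeta$ are
the conjugates of $\pi_1(N\cut\zeta)$ in $B$. Therefore \textit{changing the marking does not affect neutrality in $N$}.

Choose $w\in B$ which is not a proper power and lies in no proper free factor of $B$. If $m=1$ we take a generator, and
otherwise the product of the squares of a basis will do. Whenever $w$ fixes a vertex of some $T_z$, all of $B$ fixes
that vertex. For $q\geq1$, define a simplicial automorphism $\psi_q$ of $Y(N)$ by
\[ \psi_q(R;\,x_1,x_2,\ldots,x_s)=(R;\,w^{q}x_1,\,w^{2q}x_2,\ldots,w^{sq}x_s). \]
Geometrically, $\psi_q$ slides the boundary spheres along different powers of $w$.

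\subsection{Large twists.}

The quantity that we follow in the next proof is a form of the relative twisting of Clay and Pettet \cite{ClP}.

\begin{lemma} \label{L:twist}
Let $N$ be high, let $N'$ be an enlargement of $N$, and let $\zeta$ be any cut system in $N$. Then $\psi_q\zeta$ is
neutral in $N'$ for all sufficiently large $q$.
\end{lemma}
\begin{proof}
Let the corridor join $p_i$ to $p_j$, with $i\neq j$. Let $\widetilde N'$ be the component of the preimage of $N'$
containing $\widetilde N$, and identify $\pi_1(N')$ with its stabilizer. The corridor lifts to an arc from $\widetilde
p_i$ to $t\widetilde p_j$ for some $t\in\pi_1(N')$. A path that leaves $\widetilde N$ through $\widetilde p_i$ can only
return through $\widetilde p_i$, so $t\notin B$.

Write $x_j(\zeta)=u\,x_i(\zeta)$ with $u\in B$. Let $G_q$ be the stabilizer of that component of the preimage of
$N'\cut\psi_q\zeta$ which contains $\widetilde p_i$. It is a conjugate of $\pi_1(N'\cut\psi_q\zeta)$, and $G_q$ and $B$
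together generate $\pi_1(N')$. The component in question contains the regions $x_i(\psi_q\zeta)$ and
$t\,x_j(\psi_q\zeta)$, as these are joined by the lifted corridor. Hence $G_q$ contains the nontrivial element
\[ g_q=t\,w^{jq}\,u\,w^{-iq}. \]

Say that $g_q$ \textit{follows $w$ for $k$ periods} in a tree $T$ if both elements are hyperbolic in $T$ and there is an
edge $e$ so that $e$ and $w^ke$ lie on both axes. Let $T_0$ be the tree dual to a maximal sphere system containing $o$.

\medskip
\noindent{\bf Claim 1.} For large $q$, the element $g_q$ follows $w$ for $r+1$ periods in $T_0$.
\medskip

The action on $T_0$ is free, so the stabilizer of the axis $\ell$ of $w$ is $\langle w\rangle$, and distinct translates
of $\ell$ have bounded intersection. In particular $t\ell\neq\ell$.

Suppose first that $u\notin\langle w\rangle$. The expression for $g_q$ determines a $g_q$--invariant path made of
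segments of $jq$ and $iq$ periods in translates of $\ell$, joined by paths whose lengths do not depend on $q$.
Consecutive translates form a pair equivalent to $(\ell,t\ell)$ or to $(\ell,u\ell)$. So the backtracking at each
junction is bounded independently of $q$. One of the segments of $iq$ periods lies in $\ell$, and all but a bounded part
of it lies on the axis of $g_q$.

If $u\in\langle w\rangle$, then $g_q=t\,w^{(j-i)q}u$, and the same argument applies with segments of $|j-i|q$ periods.
This proves the claim.

\medskip
\noindent{\bf Claim 2.} Let $T\to T'$ be a collapse map, with $w$ hyperbolic in $T'$, and let $k\geq1$. If $g_q$ follows
$w$ for $k$ periods in $T'$, then it does so in $T$. If it follows $w$ for $k+1$ periods in $T$, then it follows $w$ for
$k$ periods in $T'$.
\medskip

A collapse map sends the axis of an element onto its axis or onto its fixed vertex, and each edge of $T'$ has exactly
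one preimage edge. This gives the first statement. For the second, suppose $e$ and $w^{k+1}e$ lie on both axes. Since
$w$ is hyperbolic in $T'$, some edge $e_1$ in the period from $e$ to $we$ is not collapsed. The images of $e_1$ and
$w^ke_1$ are the required edges.

\medskip

Now take $q$ as in Claim 1 and let $z\in E(N'\cut\psi_q\zeta)$. Choose a geodesic $o=z_0,z_1,\ldots,z_a=z$, so that
$a\leq r$. It gives a sequence of collapse maps
\[ T_0\to T_{z_0}\leftarrow T_{z_0\cup z_1}\to T_{z_1}\leftarrow\cdots\to T_{z_a}. \]
Since $N$ is high, $B$ is not elliptic in $T_{z_b}$ for $b<a$. Thus $w$ is hyperbolic in every tree of the sequence
except possibly the last. By Claim 2, $g_q$ follows $w$ for at least one period in the next to last tree. So in that
tree there is an edge $e$ with $e$ and $we$ on the axis of $g_q$.

The group $G_q$ fixes a vertex $c\in T_z$. The last map therefore collapses the axis of $g_q$ to $c$. It sends both $e$
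and $we$ to $c$, so $wc=c$. It follows that $B$ fixes $c$, and hence so does $\langle G_q,B\rangle=\pi_1(N')$. That is,
$z\in E(N')$.
\end{proof}

\subsection{Crossing one sphere at a time.}

Let $K$ be a finite subcomplex of $\NN(N)$. A \textit{re-marking} of $K$ is a choice of vertices $x_1(\eta),\ldots,
x_s(\eta)\in R_\eta$ for every simplex $\eta\subset K$, compatible with the collapse maps. A re-marking is the same
thing as a simplicial map $K\to\NN(N)$ that preserves the unmarked trees. The inclusion and $\psi_q|_K$ are examples.

Suppose that $y$ is a vertex of $K$, that $e$ is an edge of $R_y$, and that for some $i$ the vertex $x_i(\eta)$ is an
endpoint of $e$ in $R_\eta$ for every simplex $\eta$ containing $y$. Moving each of these $x_i(\eta)$ to the other
endpoint of $e$ gives a new re-marking, since $e$ is collapsed in the faces that omit $y$. We call this operation a
\textit{crossing at $y$}.

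\begin{lemma} \label{L:cross}
Any two re-markings of $K$ are related by a finite sequence of crossings.
\end{lemma}
\begin{proof}
We may change the marked points one index at a time. So suppose the two re-markings differ only in one marked point,
which we denote by $x(\eta)$ in the first and $x'(\eta)$ in the second. Consider the finite set of pairs $(y,e)$, where
$y$ is a vertex of $K$ and $e$ is an edge of $R_y$ separating $x(y)$ from $x'(y)$. If this set is empty then $x=x'$.
Otherwise, let $U(y,e)\subset\partial B$ be the side of $e$ facing $x(y)$, and choose a pair for which $U(y,e)$ is
minimal under inclusion.

Let $\eta$ contain $y$. The geodesic from $x(\eta)$ to $x'(\eta)$ in $R_\eta$ passes through $e$. If it met another edge
$e_1$ before $e$, then $e_1$ would give a pair $(y_1,e_1)$ in our set with $U(y_1,e_1)\subset U(y,e)$. This inclusion
would be proper, because $R_\eta$ has nontrivial vertex stabilizers and so branches at every vertex. Therefore $x(\eta)$
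is an endpoint of $e$. We may thus perform a crossing at $y$, and this removes $(y,e)$ from the set without adding any
pair.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:key}]
The proof is by induction on the rank $m\geq1$ of $N$. A neutral system has at most $m-1$ spheres, so $\dim K\leq m-2$.
By Theorem \ref{T:HV}, $K$ is null-homotopic in a finite subcomplex $K^+\subset Y(N)$. By Lemma \ref{L:twist},
$\psi_q(K^+)\subset W$ for large $q$. Hence $\psi_q|_K$ is null-homotopic in $W$. If $m=1$ then $K$ is empty, and we are
done.

Let $m\geq2$. By Lemma \ref{L:cross}, it is enough to show that re-markings $\phi$ and $\phi'$ which differ by one
crossing are homotopic in $W$. Let $J$ be the link in $K$ of the vertex at which the crossing occurs. Let $y$ and $y'$
be the images of this vertex under $\phi$ and $\phi'$, and let $p$ be the boundary sphere whose marked point moves.

For each simplex $\eta\subset\phi(J)$, and for $\eta=\emptyset$, the sphere $y'$ is obtained by tubing $y$ to $p$ along
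an arc disjoint from $\eta$. So $y$, $y'$ and $p$ cobound a three-holed sphere $P$ disjoint from $\eta$. Let $N^\circ$
be the other component of $N$ cut along $y\cup y'$. Then $\eta$ is a cut system in $N^\circ$, and up to conjugacy
\[ \pi_1(N^\circ\cut\eta)=\pi_1(N\cut(y\cup\eta)). \]
All the systems $y\cup\eta$ are neutral in $N$. It follows that $N^\circ$ is a high piece of rank $m-1$, and that
$\phi(J)\subset\NN(N^\circ)$.

Next we check that $N_b\cut y$ and $N_b\cut y'$ are enlargements of $N^\circ$ for every $b$. A corridor for $N$ in $N_b$
with neither endpoint on $p$ is already a corridor for $N^\circ$. If it has an endpoint on $p$, we extend it through $P$
to $y'$ in the first case, and to $y$ in the second.

By induction, $\phi|_J$ extends to a map $\mu$ from the cone on $J$ into
\[ W^\circ=Y(N^\circ)\cap\bigcap_{b=1}^l\Big(\NN(N_b\cut y)\cap\NN(N_b\cut y')\Big). \]
If $\zeta\in W^\circ$, then $y\cup\zeta$ is a cut system in $N$, the piece $N_b\cut(y\cup\zeta)$ has positive rank, and
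\[ E(N_b\cut(y\cup\zeta))=E(N_b\cut y)=E(N_b). \]
The last equality is Lemma \ref{L:span} applied to $y$. Thus the cone $y*W^\circ$ lies in $W$, and so does $y'*W^\circ$
for the same reason.

The maps $\phi$ and $\phi'$ agree outside the open star of our vertex. The closed star is the cone on $J$, and on it
both $\phi$ and $\mu$ take values in the contractible complex $y*W^\circ$. So they are homotopic rel $J$ in $W$. The
same is true of $\phi'$ and $\mu$. Hence $\phi$ and $\phi'$ are homotopic in $W$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Retracting away from the base point.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Dual cells.}

We need a version of the bad simplex argument (compare \cite{tethers}) that keeps track of distances.

\begin{lemma} \label{L:dual}
Let $L_0\subset L$ be finite subcomplexes of $\SS$, and call a simplex of $L$ {\em bad} if it is not in $L_0$. Suppose
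that each bad simplex $\alpha$ is assigned a subcomplex $W(\alpha)\subset\lk_\SS(\alpha)$ so that
\begin{enumerate}
\item $W(\beta)\subset W(\alpha)$ whenever $\alpha\subset\beta$, and
\item every map from a finite complex of dimension at most $\dim L-|\alpha|$ to $\bigcup_{\beta\supsetneq\alpha}W(\beta)$
is null-homotopic in $W(\alpha)$.
\end{enumerate}
Then there is a map $\theta:L\to\SS$ which is the identity on $L_0$ and moves points a distance at most $2$. Each point
of $L-L_0$ is sent into a simplex $\tau\cup\zeta$, where $\zeta\in W(\alpha)$ for some bad $\alpha$, and
$\tau\subsetneq\alpha$ is empty or lies in $L_0$.
\end{lemma}
\begin{proof}
For a bad simplex $\alpha$, let $D(\alpha)$ be the subcomplex of the barycentric subdivision of $L$ spanned by the
barycenters of the simplices containing $\alpha$. It is the cone on $\bigcup_{\beta\supsetneq\alpha}D(\beta)$, which has
dimension at most $\dim L-|\alpha|$. By (1), (2) and downward induction on $|\alpha|$, we can define $\theta$ on the
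union of these cones with $\theta(D(\alpha))\subset W(\alpha)$.

A simplex of the subdivision that is not in $L_0$ corresponds to a chain of simplices of $L$. Let $\alpha$ be the
smallest bad member of the chain and $\tau$ the largest member in $L_0$, if there is one. A point of our simplex has the
form $(1-c)a+cb$ with $a\in\tau$ and $b\in D(\alpha)$, and we send it to $(1-c)a+c\,\theta(b)$. This makes sense because
$\theta(b)\in\lk_\SS(\alpha)$. Any vertex of $\alpha$ is within distance $1$ of both the point and its image.
\end{proof}

We can now prove
\smallskip

\noindent{\bf Theorem \ref{T:retract}.} \textit{For every $r\geq 0$ and every finite subcomplex $L\subset Y_r$ there is
a map $\theta:L\to Y_{r+1}$ which is the identity on $L\cap Y_{r+1}$ and moves points a distance at most $2$.
Consequently every $Y_r$ is $(n-3)$--connected.}

\begin{proof}
We use the notation of Section \ref{S:slide} for this value of $r$. Let $L_0=L\cap Y_{r+1}$, and for a bad simplex
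$\alpha$ set
\[ W(\alpha)=Y(M\cut\alpha)\cap\bigcap_{\tau\subsetneq\alpha}\NN(M\cut\tau), \]
where $\tau=\emptyset$ is included. If $\alpha\subsetneq\beta$, then
\[ W(\beta)\subset W(\alpha)\cap\NN(M\cut\alpha). \]
The piece $M\cut\alpha$ is high. Each $M\cut\tau$ is an enlargement of it, since an arc crossing a sphere of
$\alpha-\tau$ is a corridor. So Proposition \ref{P:key} verifies the second hypothesis of Lemma \ref{L:dual}.

Let $\theta$ be the resulting map, and let $\tau\cup\zeta$ be as in the conclusion of that lemma. Since $\zeta$ is
neutral in $M\cut\tau$, the piece $M\cut(\tau\cup\zeta)$ has positive rank and
\[ E(M\cut(\tau\cup\zeta))=E(M\cut\tau)=\emptyset. \]
Thus $\theta(L)\subset Y_{r+1}$.

Finally, a sphere of dimension at most $n-3$ in $Y_r$ bounds a ball in $Y_0$, by Theorem \ref{T:HV}. Applying the first
statement $r$ times moves the ball into $Y_r$ without moving its boundary.
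\end{proof}

\subsection{Small fillings.}

To obtain local connectivity we must also control where the fillings go. In the next two lemmas $-1\leq j\leq n-3$, and
all constants are integers.

\begin{lemma} \label{L:bounded}
For every $D$ there is $D_1=D_1(D,n)$ so that any map $g:S^j\to Y_0$ lying within $D$ of a vertex $v\in\SS$ extends to a
map $B^{j+1}\to Y_0$ lying within $D_1$ of $v$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:surgery}(1), $g$ extends to a map of $B^{j+1}$ into a finite subcomplex $L\subset\SS$ at bounded
distance from $v$. By cellular approximation rel boundary we may assume that $\dim L\leq n-2$. Let $L_0=L\cap Y(M)$.

For a bad simplex $\alpha$, let $W(\alpha)$ be the join of the complexes $Y(N)$, as $N$ ranges over the components of
$M$ cut along $\alpha$. Then $W(\beta)\subset W(\alpha)$ for $\alpha\subset\beta$. There are at least two components, so
their ranks add up to at least $n-|\alpha|+1$. By Theorem \ref{T:HV}, $W(\alpha)$ is $(n-|\alpha|-1)$--connected, and so
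Lemma \ref{L:dual} applies.

If $\tau\subset\alpha$ is empty or a cut system and $\zeta\in W(\alpha)$, then $\tau\cup\zeta$ is a cut system. Hence
composing with $\theta$ gives an extension of $g$ into a finite subcomplex of $Y(M)$, still at bounded distance from
$v$. A second cellular approximation moves it into the $(n-2)$--skeleton, which lies in $Y_0$.
\end{proof}

\begin{lemma} \label{L:fill}
For every $D$ there is $D'=D'(D,n)$ with the following property. If $h(v)\geq r$ and $g:S^j\to Y_{r-D}$ lies within $D$
of $v$, then $g$ extends to a map $B^{j+1}\to Y_{r-D'}$ lying within $D'$ of $v$.
\end{lemma}
\begin{proof}
Let $D_1$ be given by Lemma \ref{L:bounded}, and put
\[ s=\kappa+2\delta+1,\qquad D_2=D_1+2s,\qquad A=D+D_2+s,\qquad D'=A+2\delta. \]
If $r\leq A$ then $Y_{r-D'}=Y_0$, and Lemma \ref{L:bounded} suffices. Otherwise let $o'$ be the vertex of height $r-A$
on a geodesic $[o,v]$. Define $Y'_i$ in the same way as $Y_i$, but with $o'$ as the base point.

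For $\sigma\in Y_{r-D}$ we have $d(o',Z(\sigma))\geq A-D\geq s$. So $g$ takes values in $Y'_s$. Extend $g$ by Lemma
\ref{L:bounded}, and then apply Theorem \ref{T:retract} with base point $o'$ a total of $s$ times. This does not change
the map on the boundary. We obtain an extension $B^{j+1}\to Y'_s$ lying within $D_2$ of $v$.

It remains to see that this extension takes values in $Y_{r-D'}$. Let $\sigma$ be the smallest simplex containing some
point of its image, and let $x$ be a vertex of $\sigma$ with $d(x,v)\leq D_2$. Suppose that some $z\in Z(\sigma)$ has
$h(z)<r-A-2\delta$. Consider a geodesic quadrilateral with vertices $o,v,x,z$. The point $o'$ is within $2\delta$ of one
of the sides $[v,x]$, $[x,z]$, $[z,o]$. The first is excluded because $d(o',v)\geq A>D_2+2\delta$, and the third by
comparing heights. Since $x,z\in Z(\sigma)$, Lemma \ref{L:surgery}(2) now gives
\[ d(o',Z(\sigma))\leq 2\delta+\kappa<s. \]
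This contradicts $\sigma\in Y'_s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Connectivity at infinity.}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Approximation.}

\begin{lemma} \label{L:approx}
For every $D$ there is $D'=D'(D,n)$ with the following property. Let $P$ be a finite complex of dimension at most $n-2$
and $Q\subset P$ a subcomplex. Let $a:P\to\SS^{(0)}$ be a function with $h\circ a\geq r$, so that every point of $P$ has
a neighborhood whose image has diameter at most $D$. Then any map $\phi:Q\to Y_{r-D}$ with $d(\phi,a)\leq D$ extends to
a map $\phi:P\to Y_{r-D'}$ with $d(\phi,a)\leq D'$.
\end{lemma}
\begin{proof}
Subdivide $P$ so that the image under $a$ of each simplex has diameter at most $D$. Extend $\phi$ over the simplices not
in $Q$ in order of increasing dimension, using Lemma \ref{L:fill} with $v$ the value of $a$ at the barycenter. The
constant is enlarged once for each dimension.
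\end{proof}

We first deduce
\smallskip

\noindent{\bf Theorem \ref{T:infinity}.} \textit{There is a constant $C=C(n)$ so that, for all $r\geq 0$ and $k\leq
n-3$, every $k$--sphere in the subcomplex of $\SS$ spanned by the vertices of height at least $r+C$ is null-homotopic in
the subcomplex spanned by the vertices of height at least $r$.}

\begin{proof}
Let $f$ be such a sphere, and let $a(x)$ be the vertex chosen for the point $f(x)$. Lemma \ref{L:approx}, with $D=2$ and
$Q$ empty, gives a map $\phi:S^k\to Y_{r+C-D'}$ within $D'$ of $f$. Triangulate $S^k$ so finely that $f$ has diameter at
most $2$ on each simplex. Applying Lemma \ref{L:surgery}(1) to the cells of $S^k\times[0,1]$ in order of dimension, we
obtain a homotopy from $f$ to $\phi$ that stays within some $D''=D''(n)$ of $f$. By Theorem \ref{T:retract}, $\phi$ is
null-homotopic in $Y_{r+C-D'}$. So any $C>\max\{D',D''\}$ will do.
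\end{proof}

\subsection{Filling spheres in the boundary.}

We pass to the boundary by successive approximation, as in \cite{BM} and \cite{wright}, and prove
\smallskip

\noindent{\bf Theorem \ref{T:main}} (Linear connectivity). \textit{For any visual metric on $\partial\SS$ there is a
constant $\Lambda$ with the following property. If $0\leq k\leq n-3$, then every map $f:S^k\to\partial\SS$ extends to a
map $\bar f:B^{k+1}\to\partial\SS$ with ${\rm diam}\,\bar f(B^{k+1})\leq\Lambda\,{\rm diam}\,f(S^k)$. In particular,
$\partial\SS$ is $(n-3)$--connected and locally $(n-3)$--connected.}

\begin{proof}
In this proof $C$ denotes a constant depending only on $n$, which may increase from line to line. We may assume that $f$
is not constant. Let $r_0\geq0$ be the largest integer with $(f(x)|f(x'))\geq r_0$ for all $x,x'\in S^k$. Then ${\rm
diam}\,f(S^k)$ is comparable to $e^{-\epsilon r_0}$.

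For each $r\geq r_0$ and $x\in S^k$, choose a vertex $a_r(x)$ of height $r$ with $(a_r(x)|f(x))\geq r-C$. By
hyperbolicity $d(a_r,a_{r+1})\leq C$, and $d(a_r(x),a_r(x'))\leq C$ whenever $(f(x)|f(x'))\geq r$. In particular $a_r$
has diameter at most $C$ near each point, and $a_{r_0}$ has diameter at most $C$ on all of $S^k$.

By Lemma \ref{L:approx} there are a constant $D_1=D_1(n)$ and maps
\[ \phi_r:S^k\to Y_{r-D_1} \qquad\mbox{with}\qquad d(\phi_r,a_r)\leq D_1. \]
Apply the same lemma to $S^k\times[0,1]$, and apply Lemma \ref{L:fill} to $\phi_{r_0}$. We find a constant
$D_2=D_2(n)\geq D_1$ for which there are
\begin{itemize}
\item homotopies $H_r$ from $\phi_r$ to $\phi_{r+1}$ in $Y_{r-D_2}$, staying within $D_2$ of $a_r$, and
\item an extension $\Phi_{r_0}:B^{k+1}\to Y_{r_0-D_2}$ of $\phi_{r_0}$ whose image has diameter at most $C$.
\end{itemize}

\medskip
\noindent{\bf Claim.} For all $r\geq r_0$ there are extensions $\Phi_r:B^{k+1}\to Y_{r-D_2}$ of $\phi_r$, with
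$d(\Phi_r,\Phi_{r+1})\leq C$.
\medskip

Suppose $\Phi_r$ is given. By compactness, there is $\lambda<1$ so that $d(\Phi_r(x),\Phi_r(x'))\leq2$ whenever
$|x-x'|\leq1-\lambda$. Define $\Phi'(x)=\Phi_r(x/\lambda)$ for $|x|\leq\lambda$, and let $\Phi'$ be the homotopy $H_r$
on the collar $\lambda\leq|x|\leq1$. Then $\Phi'$ takes values in $Y_{r-D_2}$, and $d(\Phi',\Phi_r)\leq D_1+D_2+2$. Its
boundary values are $\phi_{r+1}$, which lie in $Y_{r+1-D_2}$.

If $r<D_2$ we take $\Phi_{r+1}=\Phi'$. Otherwise we take $\Phi_{r+1}=\theta\circ\Phi'$, where $\theta$ is given by
Theorem \ref{T:retract} for a finite subcomplex of $Y_{r-D_2}$ containing the image of $\Phi'$. This leaves the boundary
values unchanged and proves the claim.

\medskip

For each $x\in B^{k+1}$ we have $h(\Phi_r(x))\geq r-D_2$. By Section \ref{S:boundary}, the sequence $\Phi_r(x)$
converges to a point $\bar f(x)\in\partial\SS$, and
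\begin{equation} \label{E:limit}
(\Phi_r(x)\,|\,\bar f(x))\geq r-C \qquad\mbox{for all } r\geq r_0.
\end{equation}
On $S^k$ the map $\Phi_r$ is within $D_1$ of $a_r$, so $\bar f$ extends $f$.

Given $x$ and $r$, all $x'$ near $x$ satisfy $d(\Phi_r(x),\Phi_r(x'))\leq2$. For these, \eqref{E:limit} gives $(\bar
f(x)|\bar f(x'))\geq r-C$. Hence $\bar f$ is continuous. The image of $\Phi_{r_0}$ has diameter at most $C$, so in the
same way
\[ (\bar f(x)\,|\,\bar f(x'))\geq r_0-C \qquad\mbox{for all } x,x'\in B^{k+1}. \]
This bounds ${\rm diam}\,\bar f(B^{k+1})$ by a constant multiple of $e^{-\epsilon r_0}$, and so by a constant multiple
of ${\rm diam}\,f(S^k)$.

Finally, $\partial\SS$ is nonempty: repeatedly applying Theorem \ref{T:retract} to a single vertex of $Y_0$ gives a
sequence that converges to a boundary point.
\end{proof}

\end{document}
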